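\documentclass{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{quest}[thm]{Question}
\newtheorem*{rem}{Remark}

\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\ga}{\mathsf a}
\newcommand{\gb}{\mathsf b}
\newcommand{\gc}{\mathsf c}
\newcommand{\gd}{\mathsf d}

\begin{document}

\title{Growth rates for quotients of free and virtually special groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that for each $k\ge 2$, every real number in $[1,2k-1]$ is the exponential growth rate of a group with $k$ generators. This settles the problem of Grigorchuk and de la Harpe of describing the set of these growth rates. More generally, for a virtually special group with any finite generating set, the growth rates of its quotients fill an entire interval. This applies in particular to surface groups, right-angled Artin groups, Coxeter groups and closed hyperbolic $3$-manifold groups.
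\end{abstract}

\maketitle

\section{Introduction}

The problem of finding the possible values of the exponential growth rate of a group goes back to R.~Grigorchuk and P.~de la Harpe \cite{GriH}. Let $G$ be generated by a finite set $S$, and let $B(n)$ be the set of products of at most $n$ elements of $S\cup S^{-1}$. The sequence $\sharp B(n)$ is submultiplicative, so the \textit{growth rate}
\begin{equation}\label{fekete}
\delta_G=\lim_{n\to\infty} n^{-1}\ln\sharp B(n)=\inf_{n\ge1} n^{-1}\ln \sharp B(n)
\end{equation}
is well defined. A quotient of $G$ is always equipped with the image of $S$, and its growth rate is then at most $\delta_G$.

\begin{defn}
The \textit{quotient spectrum} of $(G,S)$ is the set
$$\Spec(G,S)=\{\delta_{G/N}: N \text{ is a normal subgroup of } G\}\subset[0,\delta_G].$$
If $S$ is a basis of the free group $F_k$, we write $\Omega_k=\{e^{\lambda}:\lambda\in\Spec(F_k,S)\}$.
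\end{defn}

Thus $\Omega_k\subset [1,2k-1]$ is the set of exponential growth rates of all groups with $k$ marked generators, and the problem is to describe it.

Earlier results mostly concern the two ends of the interval. At the lower end, Grigorchuk and de la Harpe \cite{GriH2} found groups with a bounded number of generators whose exponential growth rates decrease to $1$. At the upper end, Shukhov \cite{Shu} showed that small cancellation quotients have rates tending to $2k-1$, and Erschler \cite{Er} used small cancellation to produce a continuum of different rates.

The upper end has since been studied for other groups. Growth tightness, which says that $\delta_{G/N}<\delta_G$ for all infinite $N$, was proved by Arzhantseva--Lysenok \cite{AL} for hyperbolic groups and by Yang \cite{Yang} for geometric actions with a contracting element. Recently Ding--Yang proved that every acylindrically hyperbolic group is growth tight \cite{DY2}, and that $\delta_G$ is an accumulation point of its quotient spectrum \cite{DY1}. For subgroups in place of quotients, Coulon--Louvaris--Wise--Yehuda \cite{CLWY} showed that the growth rates fill an interval in free and surface groups. As far as we know, it was open whether $\Omega_k$ is dense in $[1,2k-1]$, and whether it contains any interval.

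Our main result gives the complete answer.

\begin{thm}\label{main}
For every $k\ge2$ we have $\Omega_k=[1,2k-1]$.
\end{thm}

In particular, every real number $\omega\ge1$ is the exponential growth rate of some finitely generated group. The proof also shows that nearby values are attained in two familiar countable classes.

\begin{cor}\label{dense}
For every $k\ge 2$, the exponential growth rates of finitely presented groups with $k$ generators are dense in $[1,2k-1]$. The same is true for subgroups of $GL_n(\mathbb Z)$ with $k$ generators, where $n$ is allowed to vary.
\end{cor}

By contrast, Fujiwara--Sela \cite{FS} proved that the growth rates of one hyperbolic group, taken over all its finite generating sets, form a well-ordered set.

Our second result extends Theorem \ref{main} to other groups and to arbitrary generating sets. We call a group \textit{virtually special} if it has a finite index subgroup that embeds in a right-angled Artin group.

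\begin{thm}\label{special}
If $G$ is finitely generated and virtually special, then $\Spec(G,S)=[0,\delta_G]$ for every finite generating set $S$.
\end{thm}

By the work of Haglund--Wise \cite{HW1,HW2}, Wise \cite{Wise} and Agol \cite{Agol}, this covers surface groups, finitely generated Coxeter groups, closed hyperbolic $3$-manifold groups and all cubulated hyperbolic groups. Recall next that a group is \textit{large} if a subgroup of finite index maps onto $F_2$.

\begin{cor}\label{large}
If $G$ is large, then for every finite generating set $S$ there is $c>0$ such that $[0,c]\subset \Spec(G,S)$.
\end{cor}

\begin{rem}
Some hypothesis is needed, even for hyperbolic groups. If $G$ has property (T), its infinite quotients have Cheeger constants bounded away from $0$. Hence $0$ is isolated in $\Spec(G,S)$.
\end{rem}

Let us explain the idea. Following Dal'Bo--Peign\'e--Picaud--Sambusetti \cite{DPPS}, Yang \cite{Yang} takes a large subset $A$ of $G$ and a contracting element $u$, and proves that the words $g_1ug_2u\cdots g_nu$ with $g_i\in A$ represent distinct elements. This \textit{free product of sets} gives a lower bound for the growth of $G$. We show that the same words can be told apart using only quotients of \emph{very small} growth. Each quotient keeps one binary digit of information about each $g_i$. The element $u$ is chosen so that it stores this digit, and the quotient is built so that nothing can be stored quickly.

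Taken together, these quotients have almost the growth rate of $G$. Taken one at a time, they let the growth rate climb from $0$ in small steps. The groups obtained belong to a class in which the construction can be repeated, and a limit then attains any prescribed value.

Several tools come from elsewhere. The source of small growth is the estimate of Bartholdi--Erschler \cite{BE} for inverted orbits of Grigorchuk's group; see \cite{GriH2,SS} for other small growth rates obtained from that group. Diagonal products were used by Tamuz--Zheng \cite{TZ} and Kassabov--Pak \cite{KP} to obtain a continuum of values of other invariants. Lower bounds for the growth of a quotient by concatenation of words appear in \cite{FS,DY1}.

The paper is organized as follows. Section \ref{Sprelim} collects elementary facts on growth rates. In Section \ref{Sslow} we construct quotients of small growth from labelled graphs. Section \ref{Strees} produces the set $A$ for a group acting on several trees. In Section \ref{Smain} we combine the two constructions and prove Theorem \ref{main} and the corollaries. Theorem \ref{special} is proved in Section \ref{Sspecial}, and Section \ref{Squest} lists some questions.

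\section{Growth rates of quotients}\label{Sprelim}

This section fixes notation and introduces the class of groups in which the construction is iterated.

\subsection{Notations and conventions}
Throughout, $G$ has a fixed finite generating set $S$, and $|g|$ is the word length of $g\in G$. Groups act on the right on finite sets and on binary sequences, and on the left on trees. Trees are countable and simplicial, and actions on them have no inversions.

For a group $H$ and a finite set $P$, the wreath product $H\wr\Sym(P)$ consists of the pairs $(f,\gamma)$ with $f:P\to H$ and $\gamma\in\Sym(P)$. The multiplication is
$$(f,\gamma)(f',\gamma')=(\tau\mapsto f(\tau)f'(\tau\gamma),\ \gamma\gamma').$$
For $h\in H$ and $\tau\in P$, we denote by $h_\tau$ the pair $(f,1)$ in which $f$ equals $h$ at $\tau$ and $1$ elsewhere.

\subsection{Three estimates}
The first two lemmas are standard.

\begin{lem}\label{diagonal}
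For normal subgroups $N_1,N_2$ of $G$ we have $\delta_{G/(N_1\cap N_2)}\le\delta_{G/N_1}+\delta_{G/N_2}$.
\end{lem}
\begin{proof}
A ball in $G/(N_1\cap N_2)$ injects into the product of the balls of the same radius in $G/N_1$ and $G/N_2$.
\end{proof}

\begin{lem}\label{limit}
If $N$ is the union of an increasing sequence of normal subgroups $N_i$, then $\delta_{G/N}=\lim_i\delta_{G/N_i}$.
\end{lem}
\begin{proof}
The rates $\delta_{G/N_i}$ decrease to some $\lambda\ge\delta_{G/N}$. For fixed $n$, the ball of radius $n$ in $G/N$ has the same cardinality as that in $G/N_i$ once $i$ is large. By (\ref{fekete}) this cardinality is at least $e^{\lambda n}$. Hence $\delta_{G/N}\ge\lambda$.
\end{proof}

For a finite set $A\subset G$ and $u\in G$, let $\mathcal W(A,u)$ be the set of formal words $g_1ug_2u\cdots g_nu$ with $g_i\in A$. We say that $\mathcal W(A,u)$ \textit{embeds} in $G/N$ if, for each $n$, the $(\sharp A)^n$ words with $n$ letters from $A$ have distinct values in $G/N$. The next lemma is immediate.

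\begin{lem}\label{freeproduct}
If $\mathcal W(A,u)$ embeds in $G/N$ and $A\subset B(L)$, then
$$\delta_{G/N}\ge \frac{\ln\sharp A}{L+|u|}.$$
\end{lem}

\subsection{Groups of product type}
\begin{defn}
A group is of \textit{product type} if it has a finite index subgroup that embeds in a direct product of finitely many free groups. A quotient $G/N$ is \textit{$\epsilon$-slow} if it is of product type and $\delta_{G/N}\le\epsilon$.
\end{defn}

Virtually free groups are of product type. The property passes to subgroups, finite direct products and finite index overgroups, and hence from $H$ to $H\wr\Sym(P)$. In particular, if $G/N_1$ and $G/N_2$ are of product type, then so is $G/(N_1\cap N_2)$.

\section{Slow quotients}\label{Sslow}

The aim of this section is to attach a slow quotient to a labelled finite graph. The essential point is that the bound on its growth rate will not depend on the size of the graph.

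\subsection{Inverted orbits}
Grigorchuk's group \cite{Gri} acts on finite and infinite binary sequences. It is generated by the map $\ga$, which changes the first digit, and by
$$\gb=(\ga,\gc),\qquad \gc=(\ga,\gd),\qquad \gd=(1,\gb).$$
Here the first formula means $(0x)\gb=0(x\ga)$ and $(1x)\gb=1(x\gc)$. The two entries are called the \textit{sections} at $0$ and $1$, and the sections of $\ga$ are trivial. We use the following well-known facts. The four generators are involutions, the set $V=\{1,\gb,\gc,\gd\}$ is a subgroup fixing $\rho=111\cdots$, and the action on $\{0,1\}^n$ is transitive for every $n$.

The \textit{inverted orbit} of a word $w=s_1\cdots s_m$ in the four generators is
$$O(w)=\{\rho s_{i+1}\cdots s_m: 0\le i\le m\}.$$
Let $\Delta(m)$ be the maximum of $\sharp O(w)$ over words with at most $m$ letters. The following is a weak form of a result in \cite{BE}. We include its short proof.

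\begin{lem}[Bartholdi--Erschler]\label{inverted}
$\Delta(m)/m\to0$ as $m\to\infty$.
\end{lem}
\begin{proof}
Give $\ga,\gb,\gc,\gd$ the weights $3,5,4,3$, and let $\|w\|$ be the total weight of $w$. Replacing two adjacent letters from $V$ by their product does not increase $\|w\|$. It does not change $O(w)$ either, since $V$ fixes $\rho$. So it suffices to consider words $w=s_1\cdots s_m$ with no two adjacent letters from $V$.

For $x\in\{0,1\}$, let $x_i\in\{0,1\}$ be the digit sent to $x$ by $s_{i+1}\cdots s_m$. Let $w_x$ be the word obtained by listing, for $i=1,\dots,m$, the section of $s_i$ at $x_{i-1}$. Given $i$, choose $x$ with $x_i=1$. Since $\rho=1\rho$, we have $\rho s_{i+1}\cdots s_m=x(\rho w')$ for a suffix $w'$ of $w_x$. Hence
$$\sharp O(w)\le\sharp O(w_0)+\sharp O(w_1).$$

Every letter of $w$ from $V$, except possibly an initial one, is preceded by $\ga$. The pairs $\ga\gb,\ga\gc,\ga\gd$ have weights $8,7,6$, and they contribute $7,6,5$ to $\|w_0\|+\|w_1\|$. Thus $\|w_0\|+\|w_1\|\le\frac78\|w\|+7$.

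Let $\kappa$ be the infimum of the numbers $\kappa'\ge 0$ for which $\sharp O(w)-\kappa'\|w\|$ is bounded above over all words. It is finite because $\sharp O(w)\le 1+\|w\|$. The two inequalities give $\kappa\le\frac78\kappa$, so $\kappa=0$.
\end{proof}

\subsection{A wreath product with two distant lamps}
Fix the virtually free group
$$H=(\langle z\rangle\times\langle z'\rangle)*\langle t\rangle,$$
where $z,z',t$ have order $2$. Let $\ell(h)$ be the number of syllables in the normal form of $h\in H$. At most $2\cdot3^r$ elements satisfy $\ell(h)=r$. For $(f,\gamma)\in H\wr\Sym(P)$, set $\ell(f,\gamma)=\sum_{\tau\in P}\ell(f(\tau))$.

\begin{lem}\label{slowwreath}
For every $\eta>0$ there are a set $P=\{0,1\}^n$, points $\alpha,\beta\in P$ and a constant $C$ with the following property.

Suppose that $q\in Q:=H\wr\Sym(P)$ is written as a product of the elements
\begin{equation}\label{labels}
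\ga,\ \gb,\ \gc,\ \gd,\ z_\alpha,\ z'_\alpha,\ t_\beta,
\end{equation}
in which the first four occur $m$ times in total. Then $\ell(q)\le\eta m+C$.
\end{lem}
\begin{proof}
By Lemma \ref{inverted}, choose $R\ge1$ with $2\Delta(R)\le\eta R$. Let $\alpha=1^n$. If $n$ is large, some $\beta\in P$ is at distance more than $R$ from $\alpha$ in the Schreier graph of $\ga,\gb,\gc,\gd$.

Let $s_1,\dots,s_m$ be the occurrences of $\ga,\gb,\gc,\gd$ in the product, in order. Think of each $\tau\in P$ as a particle, which is at $\tau s_1\cdots s_i$ at time $i$. If $q=(f,\gamma)$, then $f(\tau)$ is a product of letters $z,z'$ collected while the particle is at $\alpha$, and letters $t$ collected while it is at $\beta$.

A \textit{passage} of a particle is a time interval that starts with the particle at $\alpha$, ends with it at $\beta$, and contains no other visit to either point. If $\tau$ makes $r$ passages, then $\ell(f(\tau))\le2r+2$.

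Cut the times $0,\dots,m$ into at most $m/R+1$ windows of at most $R$ consecutive times. A passage lasts longer than $R$, so a particle starts at most one passage in each window. If a particle is at $\alpha$ at a time $i$ in the window $[i_0,i_1]$, then at time $i_1$ it is at $\alpha s_{i+1}\cdots s_{i_1}$. This is the prefix of length $n$ of a point of $O(s_{i_0+1}\cdots s_{i_1})$. So at most $\Delta(R)$ particles visit $\alpha$ during a window. Therefore
$$\ell(q)\le2(m/R+1)\Delta(R)+2\sharp P\le\eta m+2\Delta(R)+2\sharp P. \qedhere$$
\end{proof}

\subsection{Labelled graphs}
Let $F$ be a free group with a fixed finite basis. We view a finite $F$-set $Y$ as a graph, with an edge from $v$ to $vx$ for every $v\in Y$ and every basis letter $x$.

Fix $\eta>0$ and the group $Q$ of Lemma \ref{slowwreath}. A \textit{labelling} of $Y$ assigns to each edge either $1$ or one of the elements (\ref{labels}), in such a way that at most four edges receive one of $\ga,\gb,\gc,\gd$. For $v\in Y$ and $w\in F$, let $\varphi(v,w)\in Q$ be the product of the labels along the path that starts at $v$ and reads $w$. All labels square to $1$, so this is well defined and
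$$\varphi(v,ww')=\varphi(v,w)\varphi(vw,w').$$

\begin{prop}\label{slow}
Let $\Lambda$ be a finite index subgroup of $G$ and $\pi:\Lambda\to F$ a homomorphism. There is a constant $C_0=C_0(G,S,\Lambda,\pi)$ such that, for every $\eta>0$ and every labelled finite $F$-set $Y$, there is a normal subgroup $N$ of $G$ satisfying the following.
\begin{enumerate}
\item The quotient $G/N$ is $C_0\eta$-slow.
\item If $g,g'\in\Lambda$ and $gN=g'N$, then $\varphi(v,\pi(g))=\varphi(v,\pi(g'))$ for all $v\in Y$.
\end{enumerate}
\end{prop}
\begin{proof}
Choose a set $\Sigma\ni1$ of representatives for the right cosets of $\Lambda$. For $r\in\Sigma$ and $g\in G$, write $rg=\sigma(r,g)\,\overline{rg}$ with $\sigma(r,g)\in\Lambda$ and $\overline{rg}\in\Sigma$. Then $\sigma(r,gg')=\sigma(r,g)\sigma(\overline{r g},g')$. So there is $C_1$ such that the reduced word $w(r,g):=\pi(\sigma(r,g))$ has length at most $C_1|g|$.

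Let $G$ act on $Z=\Sigma\times Y$ by $(r,v)g=(\overline{rg},\,v\,w(r,g))$. Set $f_g(r,v)=\varphi(v,w(r,g))$. The cocycle identities for $\sigma$ and $\varphi$ show that $f_g$, together with the permutation of $Z$ induced by $g$, defines a homomorphism
$$\theta:G\to Q\wr\Sym(Z).$$
Let $N$ be its kernel. Then $G/N$ is of product type. For $g\in\Lambda$ we have $f_g(1,v)=\varphi(v,\pi(g))$, which proves (2).

Let $|g|\le n$ and fix $r\in\Sigma$. Read $w(r,g)$ from all vertices of $Y$ simultaneously. Each letter permutes $Y$, so while one letter is read, a given edge is crossed by at most one of these paths. Hence the labels $\ga,\gb,\gc,\gd$ are collected at most $4C_1n$ times by all the paths together. By Lemma \ref{slowwreath},
$$\sum_{\zeta\in Z}\ell(f_g(\zeta))\le J:=4C_1\sharp\Sigma\cdot\eta n+C\sharp Z.$$

Up to a number of choices of permutations that is independent of $n$, the element $\theta(g)$ is determined by $I=\sharp Z\cdot\sharp P$ elements of $H$ with at most $J$ syllables in total. There are at most $(J+1)^I2^I3^J$ such tuples. Since $I$ does not depend on $n$, we obtain $\delta_{G/N}\le 4C_1\sharp\Sigma\cdot\eta\ln3$.
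\end{proof}

\section{Groups acting on several trees}\label{Strees}

We now construct the set $A$ of the free product. An action on a tree is of \textit{general type} if it contains two hyperbolic elements with no common fixed end. In this section $\Lambda$ is a finite index subgroup of $G$ acting on finitely many trees $(T_j,d_j)$, subject to two conditions.
\begin{enumerate}
\item[(T1)] No nontrivial element of $\Lambda$ is elliptic in all the trees.
\item[(T2)] The action on $T_j$ is of general type for $1\le j\le D$, and it preserves a vertex or a line for $j>D$.
\end{enumerate}
Choose base vertices $o_j\in T_j$, lying in the invariant vertex or line when $j>D$. Since $\Lambda$ has finite index, $d_j(o_j,go_j)=O(|g|)$ for $g\in\Lambda$.

Given $K\ge1$, the \textit{prefix} of $g$ in $T_j$ is the initial segment of length $K$ of $[o_j,go_j]$, provided that this geodesic is long enough. If $g^{-1}$ and $g'$ do not have a common prefix, then fewer than $K$ edges cancel from each side in the concatenation of $[o_j,go_j]$ and $g[o_j,g'o_j]$.

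\begin{lem}\label{schottky}
For every $r\ge 1$ there are $K\ge1$ and $y_1,\dots,y_r\in\Lambda$ such that, for every $j\le D$, we have $d_j(o_j,y_io_j)\ge4K$ for all $i$, and the $2r$ elements $y_i^{\pm1}$ have distinct prefixes in $T_j$.
\end{lem}
\begin{proof}
For an action of general type on a tree, the $n$-th step of a simple random walk on $\Lambda$ is hyperbolic with probability tending to $1$ \cite[Theorem 1.4]{MT}. So some $y\in\Lambda$ is hyperbolic in all of $T_1,\dots,T_D$. Let $y^+_j,y^-_j$ be its fixed ends in $T_j$.

For $j\le D$, every end of $T_j$ has an infinite orbit. So the elements sending one given end to another form either the empty set or a coset of a subgroup of infinite index. A group is never a finite union of such cosets \cite{Neu}. We can therefore choose $h_1,\dots,h_r\in\Lambda$ one after another so that the $2r$ ends $h_iy_j^{\pm}$ are distinct for each $j\le D$.

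Choose $K$ so that the rays from $o_j$ to these ends have distinct initial segments of length $K$. Then take $y_i=h_iy^mh_i^{-1}$ with $m$ large.
\end{proof}

The next lemma is a version, for several trees at once, of the extension lemma of \cite{Yang2}.

\begin{lem}\label{blocks}
There are $K\ge1$ and $y_1,\dots,y_6\in\Lambda$, with $d_j(o_j,y_io_j)>2K$ for $j\le D$, such that for every large $L$ there is a set $A\subset\Lambda$ with the following properties.
\begin{enumerate}
\item $A\subset B(L+O(1))$ and $\ln\sharp A\ge\delta_GL-O(\ln L)$.
\item For $j\le D$, the distance $d_j(o_j,go_j)$ is the same for all $g\in A$ and exceeds $2K$. The prefix $p_j$ of $g$ and the prefix $q_j$ of $g^{-1}$ in $T_j$ are also the same for all $g\in A$.
\item For $j\le D$, the segments $p_j,q_j$ and the prefixes of $y_1^{\pm1},\dots,y_6^{\pm1}$ in $T_j$ are fourteen distinct segments.
\item If $g\ne g'$ are in $A$, then $g^{-1}g'$ is hyperbolic in $T_j$ for some $j\le D$.
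\end{enumerate}
The implied constants do not depend on $L$.
\end{lem}
\begin{proof}
Apply Lemma \ref{schottky} with $r=D+7$. Since $\Lambda$ has finite index, (\ref{fekete}) gives $\sharp(\Lambda\cap B(L))\ge ce^{\delta_GL}$ for some $c>0$.

Let $w\in\Lambda\cap B(L)$. In each tree, $w^{-1}$ has a common prefix with at most one $y_i$. So there is $i'\in\{7,\dots,D+7\}$ such that $w^{-1}$ and $y_{i'}$ have no common prefix in any of $T_1,\dots,T_D$. In the same way there is $i\in\{7,\dots,D+7\}$ such that $y_i^{-1}$ and $wy_{i'}$ have no common prefix in any of these trees.

Set $g=y_iwy_{i'}$. Each of the two multiplications cancels fewer than $K$ edges from each side. Hence, for $j\le D$, the geodesic $[o_j,go_j]$ consists of at least the first $3K$ edges of $[o_j,y_io_j]$, followed by a segment that ends with a translate of the last $2K$ edges of $[o_j,y_{i'}o_j]$. So it is longer than $2K$, the prefix of $g$ is that of $y_i$, and the prefix of $g^{-1}$ is that of $y_{i'}^{-1}$.

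Consider the pair $(i,i')$, the distances $d_j(o_j,go_j)$ for $j\le D$, and the vertices $go_j$ for $j>D$. By (T2), these data take a number of values that is polynomial in $L$. Let $A$ consist of the elements $g$ arising from a most frequent value. For fixed $(i,i')$ the map $w\mapsto g$ is injective, so (1), (2) and (3) hold. If $g\ne g'$ are in $A$, then $g^{-1}g'$ fixes $o_j$ for all $j>D$, and (4) follows from (T1).
\end{proof}

\section{Proof of Theorem \ref{main}}\label{Smain}

The main step is the following decomposition.

\begin{prop}\label{decomposition}
Let $G$ be of product type and $\epsilon>0$. Then $G$ has finitely many $\epsilon$-slow quotients $G/N_1,\dots,G/N_m$ such that
$$\delta_{G/(N_1\cap\dots\cap N_m)}\ge\delta_G-\epsilon.$$
\end{prop}

\subsection{Constructing the graphs}
We may assume that $\delta_G>0$. Choose a finite index subgroup $\Lambda$ and finitely many epimorphisms $\pi_j:\Lambda\to \mathsf F_j$ onto finitely generated free groups, whose kernels have trivial intersection. Fix a basis of each $\mathsf F_j$ and let $T_j$ be its Cayley tree, with $o_j=1$. Number the groups so that $\mathsf F_j$ is non-abelian exactly for $j\le D$. Then (T1) and (T2) hold. Prefixes are now the first $K$ letters of reduced words.

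Let $K$ and $y_1,\dots,y_6$ be given by Lemma \ref{blocks}. Let $L$ be large and let $A$ be the corresponding set. For $g\in A$ and $j\le D$, the reduced form of $\pi_j(g)$ is
$$\pi_j(g)=p_j\,m_j(g)\,q_j^{-1},$$
where $m_j(g)$ is a nonempty word of length $O(L)$. By Lemma \ref{blocks}(4), the words $m_1(g),\dots,m_D(g)$ determine $g\in A$.

A path in a graph is \textit{simple} if it visits no vertex twice.

\begin{lem}\label{simple}
There are a subset $A'\subset A$ with $\ln\sharp A'\ge\delta_GL-O(\ln L)$ and, for each $j\le D$, a finite $\mathsf F_j$-set $X_j$ with vertices $x_j^-,x_j^+$, such that the following holds. For every $g\in A'$, the path from $x_j^-$ reading $m_j(g)$ is simple and ends at $x_j^+$.
\end{lem}
\begin{proof}
Let $X_j$ be a set of $M=L^3$ points, on which the basis letters act by independent uniformly random permutations. Fix a point $x_j^-$. As in \cite{BS}, reveal the edges of the path reading a reduced word of length $l<M$ one at a time.

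Suppose that the path is simple so far. Then the only revealed edge at the current vertex is the one just used, and it is not the next edge because the word is reduced. So the next vertex is uniform among at least $M-l$ points, of which at most $l$ have been visited. Hence the path fails to be simple with probability at most $l^2/(M-l)$.

For $l=O(L)$ and $L$ large, this probability is less than $1/(2D)$. So for some choice of the permutations, at least half of the elements of $A$ give simple paths for all $j\le D$. The tuple of terminal vertices takes at most $M^D$ values. Let $A'$ correspond to a most frequent one.
\end{proof}

Let $\Gamma_j\subset X_j$ be the union of these simple paths, over $g\in A'$. Note that $x_j^-\ne x_j^+$. By simplicity, every edge of $\Gamma_j$ at $x_j^-$ is the first edge of one of the paths, and every edge of $\Gamma_j$ at $x_j^+$ is the last edge of one of them.

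We enlarge $\Gamma_j$ as follows. Take the subtree of $T_j$ formed by the fourteen segments of Lemma \ref{blocks}(3). Call its root $v_j$. The other endpoints of the segments are fourteen distinct leaves.
\begin{itemize}
\item Attach $\Gamma_j$ by identifying $x_j^-$ with the leaf $p_j$, and $x_j^+$ with the leaf $q_j$.
\item For $i=1,\dots,6$, join the leaves given by the prefixes of $y_i$ and $y_i^{-1}$ by a new arc. This arc reads the nonempty word obtained from $\pi_j(y_i)$ by deleting its first and last $K$ letters.
\end{itemize}

The words $\pi_j(g)$ and $\pi_j(y_i)$ are reduced. With the above description of the edges at $x_j^\pm$, this shows that no vertex of the resulting graph has two outgoing or two incoming edges with the same basis letter. So each basis letter defines a partial injection of the finite vertex set. Extend each of them to a permutation, as in the proof of M.~Hall's theorem in \cite{St}. We obtain a finite $\mathsf F_j$-set $Y_j$ with two properties.
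\begin{enumerate}
\item[(Y1)] For $g\in A'$, the word $\pi_j(g)$ reads a loop at $v_j$. It avoids the six arcs, and its edges in $\Gamma_j$ are those of the simple path reading $m_j(g)$, each crossed once.
\item[(Y2)] The word $\pi_j(y_i)$ reads a loop at $v_j$. It crosses the $i$-th arc once, and it uses no edge of $\Gamma_j$ or of the other arcs.
\end{enumerate}

\subsection{Embedding a free product of sets}
\begin{proof}[Proof of Proposition \ref{decomposition}]
Choose $\eta>0$ so that $C_0\eta\le\epsilon$ for each of the constants $C_0=C_0(G,S,\Lambda,\pi_j)$, $j\le D$, of Proposition \ref{slow}. Let $P,\alpha,\beta,Q$ be given by Lemma \ref{slowwreath}. By transitivity, there is a word $\omega(\ga,\gb,\gc,\gd)$ that sends $\alpha$ to $\beta$. In $Q$ we then have $\omega t_\beta\omega^{-1}=t_\alpha$. Define
$$u=y_5\cdot\omega(y_1,y_2,y_3,y_4)\cdot y_6\cdot\omega(y_1,y_2,y_3,y_4)^{-1}\in\Lambda.$$
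Neither $\eta$ nor $u$ depends on $L$.

For $j\le D$ and an edge $e$ of $\Gamma_j$, define a labelling of $Y_j$ as follows. The edge $e$ receives $z_\alpha$. One edge in each of the six arcs receives, in order,
$$\ga,\ \gb,\ \gc,\ \gd,\ z'_\alpha,\ t_\beta.$$
All other edges receive $1$. Let $\varphi_{j,e}$ be the associated cocycle and $N_{j,e}$ the normal subgroup given by Proposition \ref{slow}. Each $G/N_{j,e}$ is $\epsilon$-slow. Let $N$ be the intersection of these finitely many subgroups.

We claim that $\mathcal W(A',u)$ embeds in $G/N$. For $g\in A'$, set $\chi_{j,e}(g)=1$ if the path reading $m_j(g)$ contains $e$, and $\chi_{j,e}(g)=0$ otherwise. By (Y1) and (Y2), the elements $\pi_j(g)$ and $\pi_j(u)$ fix $v_j$, and
$$\varphi_{j,e}(v_j,\pi_j(g))=\big(z^{\chi_{j,e}(g)}\big)_\alpha,\qquad \varphi_{j,e}(v_j,\pi_j(u))=(z't)_\alpha.$$
So for $W=g_1ug_2u\cdots g_nu$ with $g_i\in A'$, we have $\varphi_{j,e}(v_j,\pi_j(W))=h_\alpha$, where
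$$h=(z^{\chi_{j,e}(g_1)}z')\,t\,(z^{\chi_{j,e}(g_2)}z')\,t\cdots(z^{\chi_{j,e}(g_n)}z')\,t.$$
This expression is a normal form in the free product $H$. Hence $h$ determines all the numbers $\chi_{j,e}(g_i)$.

By Proposition \ref{slow}(2), the coset $WN$ therefore determines, for all $i$ and $j$, the edge set of the path reading $m_j(g_i)$. A simple path is determined by its edge set and its initial vertex. So $WN$ determines all the words $m_j(g_i)$, and thus all the $g_i$. This proves the claim.

By Lemmas \ref{freeproduct} and \ref{simple},
$$\delta_{G/N}\ge\frac{\delta_GL-O(\ln L)}{L+O(1)+|u|}.$$
The right-hand side is at least $\delta_G-\epsilon$ when $L$ is large enough.
\end{proof}

\subsection{Attaining a prescribed value}
\begin{prop}\label{full}
Let $G$ be of product type. Then the growth rates of its quotients of product type are dense in $[0,\delta_G]$, and $\Spec(G,S)=[0,\delta_G]$.
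\end{prop}
\begin{proof}
Let $0\le\lambda<\delta_G$ and $0<\epsilon\le\delta_G-\lambda$. Take $N_1,\dots,N_m$ from Proposition \ref{decomposition}. Let $\delta_i$ be the growth rate of $G/(N_1\cap\dots\cap N_i)$, with $\delta_0=0$ corresponding to the trivial quotient. All these quotients are of product type. We have $\delta_m\ge\lambda$, and $\delta_i\le\delta_{i-1}+\epsilon$ by Lemma \ref{diagonal}. So the first $\delta_i$ that is at least $\lambda$ lies in $[\lambda,\lambda+\epsilon]$. This proves the density.

If this rate equals $\lambda$, then $\lambda\in\Spec(G,S)$. Otherwise we apply the same argument to the quotient just found, with a smaller $\epsilon$, and continue. Either the process stops at a quotient of growth rate $\lambda$, or it produces normal subgroups $M_1\subset M_2\subset\cdots$ of $G$ with
$$\lambda<\delta_{G/M_n}\le\lambda+1/n.$$
In the second case, the quotient of $G$ by $\bigcup_nM_n$ has growth rate $\lambda$ by Lemma \ref{limit}.
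\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
The group $F_k$ is of product type, and its growth rate with respect to a basis is $\ln(2k-1)$. Apply Proposition \ref{full}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{dense}]
Every normal subgroup of $F_k$ is an increasing union of normal closures of finite sets. So the first assertion follows from Theorem \ref{main} and Lemma \ref{limit}. A finitely generated group of product type embeds in some $GL_n(\mathbb Z)$: embed the free groups in $SL_2(\mathbb Z)$ and induce the resulting representation from the finite index subgroup. So the second assertion follows from the density in Proposition \ref{full}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{large}]
Let a finite index subgroup map onto $F_2$ with kernel $M$. The subgroup $M$ has finitely many conjugates in $G$. Let $N$ be their intersection. Then $G/N$ is of product type, and it has positive growth rate because a subgroup of it maps onto $F_2$. Apply Proposition \ref{full} to $G/N$.
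\end{proof}

\section{Virtually special groups}\label{Sspecial}

To pass to other groups, it is enough to find quotients of product type with almost full growth. A second free product of sets provides them. Recall that a subgroup is \textit{separable} if it is an intersection of subgroups of finite index.

\begin{prop}\label{approx}
Suppose that a finite index subgroup $\Lambda$ of $G$ acts on finitely many trees $T_j$, that the edge stabilizers are separable in $\Lambda$, and that \textup{(T1)} holds. Then for every $\epsilon>0$ there is a quotient $G/N$ of product type with $\delta_{G/N}\ge\delta_G-\epsilon$.
\end{prop}
\begin{proof}
We first check that (T2) holds after renumbering. The group $\Lambda$ is finitely generated. By the classification of actions on trees, the only case to consider is that $\Lambda$ fixes an end $\xi$ of $T_j$ and contains a hyperbolic element. Translation towards $\xi$ is then a nonzero homomorphism $\Lambda\to\mathbb Z$, whose kernel consists of elliptic elements. Let $h$ map to the positive generator of its image, and let $e$ be an edge on the axis of $h$.

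An element fixing $e$ fixes the ray from $e$ to $\xi$. So the stabilizers satisfy $\Lambda_e\subset\Lambda_{he}=h\Lambda_eh^{-1}$. In each finite quotient of $\Lambda$ these two groups have images of the same order, hence the same image. By separability, $\Lambda_e=\Lambda_{he}$. An elliptic element fixes $h^ne$ for large $n$, and therefore for all $n\in\mathbb Z$. Thus the axis of $h$ is invariant under $\Lambda$, as required.

Let $L$ be large and let $A$ be given by Lemma \ref{blocks}. For $j\le D$, let $o_j'$ be the last common vertex of the distinct segments $p_j$ and $q_j$. Let $e_j^+$ and $e_j^-$ be the edges of $p_j$ and $q_j$ that follow $o_j'$. They are distinct. For $g\in A$, the geodesic $\gamma_j(g)=[o_j',go_j']$ is a subsegment of $[o_j,go_j]$. It starts with $e_j^+$, ends with $ge_j^-$, and has length independent of $g$. So for $g_1,\dots,g_n\in A$, the path
\begin{equation}\label{normalpath}
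\gamma_j(g_1)\cdot g_1\gamma_j(g_2)\cdots (g_1\cdots g_{n-1})\gamma_j(g_n)
\end{equation}
is a geodesic.

Let $E_j$ be the finite set consisting of $e_j^-$ and the edges of all $\gamma_j(g)$, $g\in A$. By separability, there is a finite index normal subgroup $M$ of $\Lambda$ such that, for each $j\le D$, distinct edges of $E_j$ have distinct images in the graph $M\backslash T_j$. The group $\Lambda$ acts on this graph. Any two consecutive edges of (\ref{normalpath}) form a $\Lambda$-translate of two distinct edges of $E_j$. Hence the projection of (\ref{normalpath}) to $M\backslash T_j$ has no backtracking.

Projecting $[o_j',go_j']$ for $g\in M$ defines a homomorphism $\psi_j$ from $M$ to the fundamental group of $M\backslash T_j$, which is free. Let $N$ be the intersection of the finitely many $G$-conjugates of the subgroups $\ker\psi_j$, $j\le D$. Then $G/N$ is of product type.

We claim that $\mathcal W(A,1)$ embeds in $G/N$. Suppose that $g_1'\cdots g_n'=\nu g_1\cdots g_n$ with $\nu\in N$ and all $g_i,g_i'\in A$. Since $\psi_j(\nu)=1$, the two paths (\ref{normalpath}) have projections that are homotopic relative to their endpoints. Neither projection backtracks, so they are equal. In particular, $\gamma_j(g_1)$ and $\gamma_j(g_1')$ have the same projection, and so they coincide by the choice of $M$. Thus $g_1^{-1}g_1'$ fixes $o_j'$ for all $j\le D$, and $g_1=g_1'$ by Lemma \ref{blocks}(4). Cancelling $g_1$ in $G/N$ and repeating the argument proves the claim.

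Lemma \ref{freeproduct} now gives $\delta_{G/N}\ge(\delta_GL-O(\ln L))/(L+O(1))$, which is at least $\delta_G-\epsilon$ for large $L$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{special}]
Let $\Lambda$ be a finite index subgroup of $G$ contained in a right-angled Artin group $\mathcal A$. Since $\Lambda$ is finitely generated, we may take the defining graph to be finite. For each vertex $x$ of this graph, $\mathcal A$ is an HNN extension with stable letter $x$ over the subgroup generated by the link of $x$. Let $T_x$ be the Bass--Serre tree.

The edge stabilizers of $T_x$ are retracts of the residually finite group $\mathcal A$. So they are separable, and their intersections with $\Lambda$ are separable in $\Lambda$. A nontrivial element of $\mathcal A$ is conjugate to a nonempty cyclically reduced word, and it is hyperbolic in $T_x$ for every generator $x$ occurring in that word. So (T1) holds.

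Let $0\le\lambda<\delta_G$. By Proposition \ref{approx}, some quotient of $G$ of product type has growth rate at least $\lambda$. By Proposition \ref{full}, that group has a quotient of growth rate exactly $\lambda$. The value $\delta_G$ is attained by $G$ itself.
\end{proof}

\section{Some open questions}\label{Squest}

Our quotients are built from subgroups of finite index, so the method does not reach groups that have few of them. Property (T) forces a gap at the bottom of the quotient spectrum, but by \cite{DY1} an acylindrically hyperbolic group has no gap at the top.

\begin{quest}
Let $G$ be acylindrically hyperbolic. Does $\Spec(G,S)$ contain an interval $[\delta_G-\epsilon,\delta_G]$ with $\epsilon>0$? Can it have infinitely many gaps?
\end{quest}

The asymptotic entropy and the spectral radius of a random walk also vary monotonically under quotients, and each takes a continuum of values \cite{TZ,KP}.

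\begin{quest}
For the simple random walk on the quotients of $F_k$, do the asymptotic entropies fill an interval? Do the spectral radii?
\end{quest}

\begin{rem}
Lemmas \ref{diagonal} and \ref{limit} have analogues for the entropy, and slow quotients have small entropy. What is missing is the lower bound of Proposition \ref{decomposition}, since the element $u$ cannot be inserted into a random path at will.
\end{rem}

\begin{thebibliography}{99}

\bibitem{Agol} I. Agol, \emph{The virtual Haken conjecture}, with an appendix by I. Agol, D. Groves and J. Manning, Doc. Math. \textbf{18} (2013), 1045--1087.

\bibitem{AL} G. Arzhantseva and I. Lysenok, \emph{Growth tightness for word hyperbolic groups}, Math. Z. \textbf{241} (2002), 597--611.

\bibitem{BE} L. Bartholdi and A. Erschler, \emph{Growth of permutational extensions}, Invent. Math. \textbf{189} (2012), 431--455.

\bibitem{BS} A. Broder and E. Shamir, \emph{On the second eigenvalue of random regular graphs}, 28th Annual Symposium on Foundations of Computer Science, IEEE, 1987, 286--294.

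\bibitem{CLWY} R. Coulon, M. Louvaris, D. Wise and G. Yehuda, \emph{On the growth spectrum of hyperbolic groups}, arXiv:2607.02147.

\bibitem{DPPS} F. Dal'Bo, M. Peign\'e, J.-C. Picaud and A. Sambusetti, \emph{On the growth of quotients of Kleinian groups}, Ergodic Theory Dynam. Systems \textbf{31} (2011), 835--851.

\bibitem{DY1} L. Ding and W. Yang, \emph{Sublinear projection tracking in acylindrically hyperbolic groups}, arXiv:2607.25555.

\bibitem{DY2} L. Ding and W. Yang, \emph{Growth gaps and exponential genericity in acylindrically hyperbolic groups}, arXiv:2607.25578.

\bibitem{Er} A. Erschler, \emph{Growth rates of small cancellation groups}, Random walks and geometry, de Gruyter, Berlin, 2004, 421--430.

\bibitem{FS} K. Fujiwara and Z. Sela, \emph{The rates of growth in a hyperbolic group}, Invent. Math. \textbf{233} (2023), 1427--1470.

\bibitem{Gri} R. Grigorchuk, \emph{Degrees of growth of finitely generated groups and the theory of invariant means}, Izv. Akad. Nauk SSSR Ser. Mat. \textbf{48} (1984), 939--985.

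\bibitem{GriH} R. Grigorchuk and P. de la Harpe, \emph{On problems related to growth, entropy, and spectrum in group theory}, J. Dynam. Control Systems \textbf{3} (1997), 51--89.

\bibitem{GriH2} R. Grigorchuk and P. de la Harpe, \emph{Limit behaviour of exponential growth rates for finitely generated groups}, Essays on geometry and related topics, Monogr. Enseign. Math. \textbf{38}, 2001, 351--370.

\bibitem{HW1} F. Haglund and D. Wise, \emph{Special cube complexes}, Geom. Funct. Anal. \textbf{17} (2008), 1551--1620.

\bibitem{HW2} F. Haglund and D. Wise, \emph{Coxeter groups are virtually special}, Adv. Math. \textbf{224} (2010), 1890--1903.

\bibitem{KP} M. Kassabov and I. Pak, \emph{Monotone parameters on Cayley graphs of finitely generated groups}, preprint, 2024.

\bibitem{MT} J. Maher and G. Tiozzo, \emph{Random walks on weakly hyperbolic groups}, J. Reine Angew. Math. \textbf{742} (2018), 187--239.

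\bibitem{Neu} B. H. Neumann, \emph{Groups covered by permutable subsets}, J. London Math. Soc. \textbf{29} (1954), 236--248.

\bibitem{SS} R. Sauer and E. Schesler, \emph{An acylindrically hyperbolic group of non-uniform exponential growth}, arXiv:2606.15945.

\bibitem{Shu} A. Shukhov, \emph{On the dependence of the growth rate on the length of the defining relator}, Math. Notes \textbf{65} (1999), 510--515.

\bibitem{St} J. Stallings, \emph{Topology of finite graphs}, Invent. Math. \textbf{71} (1983), 551--565.

\bibitem{TZ} O. Tamuz and T. Zheng, \emph{On the spectrum of asymptotic entropies of random walks}, preprint, 2019.

\bibitem{Wise} D. Wise, \emph{The structure of groups with a quasiconvex hierarchy}, Annals of Mathematics Studies \textbf{209}, Princeton University Press, 2021.

\bibitem{Yang} W. Yang, \emph{Growth tightness for groups with contracting elements}, Math. Proc. Cambridge Philos. Soc. \textbf{157} (2014), 297--319.

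\bibitem{Yang2} W. Yang, \emph{Statistically convex-cocompact actions of groups with contracting elements}, Int. Math. Res. Not. (2019), no. 23, 7259--7323.

\end{thebibliography}

\end{document}
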